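\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\title{Singularities of leaf closures and the Bernstein inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rad}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Leaf}{\mathcal{L}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\VA}{\operatorname{V}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

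\begin{document}
\begin{abstract}
We consider filtered quantizations of Poisson varieties with finitely many symplectic leaves. Losev's theorems on the Bernstein inequality for these algebras assume that the leaves have finite algebraic fundamental groups and, for non-simple modules, that the regular bimodule has finite length. We show that the first assumption always holds for positive filtrations, because the normalization of every leaf closure has symplectic singularities. This applies to all linear Hamiltonian reductions. We then prove the Bernstein equality for all holonomic modules with neither assumption. Finally, for every symplectic reflection algebra $H_{1,c}$, we prove that the regular bimodule has finite length and that all finitely generated modules satisfy the Bernstein inequality.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Bernstein inequality}
A nonzero module over the Weyl algebra of $\C^{2n}$ has Gelfand-Kirillov dimension at least $n$. For an algebra $\A$ that is not simple, the natural bound for a module $M$ involves its annihilator $\I$. In terms of associated varieties it reads
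\begin{equation}\label{eq:B}
2\dim \VA(M)\geqslant \dim \VA(\A/\I).
\end{equation}
This can fail for a filtered algebra with commutative associated graded, as shown by an example of Etingof, \cite[Section 3.4]{L}. Losev proposed that the right condition on $\A$ is finiteness of the number of symplectic leaves.

\subsection{Algebras of interest}
We work over $\C$. Let $\A$ be a $\Z_{\geqslant 0}$-filtered algebra such that $\gr\A$ is finite over its center $C$, the algebra $C$ is finitely generated and inherits a Poisson bracket of negative degree, and $X=(\Spec C)_{red}$ has finitely many symplectic leaves. We call such algebras {\it admissible}; the precise definition is in Section \ref{SS_gen}. We call $\A$ {\it positive} if moreover $\dim\A_{\leqslant 0}<\infty$. Quantized conical symplectic resolutions, quantum Hamiltonian reductions of Weyl algebras and symplectic reflection algebras are all positive.

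Modules are assumed to be finitely generated. The variety $\VA(M)\subset X$ is the support of $\gr M$ for a good filtration. Following \cite{L}, we call $M$ {\it holonomic} if $\VA(M)$ meets every leaf in an isotropic subvariety.

The main results of \cite{L} involve two further hypotheses.
\begin{itemize}
\item[(FG)] Every leaf of $X$ has finite algebraic fundamental group.
\item[(FL)] The $\A$-bimodule $\A$ has finite length.
\end{itemize}
Namely, \cite[Theorems 1.1 and 1.2]{L} assert (\ref{eq:B}), with equality for holonomic $M$, when (FG) holds and $M$ is simple, and when both (FG) and (FL) hold and $M$ is arbitrary.

\subsection{Main results}
Our first theorem removes (FG) for positive algebras by proving that it always holds.

\begin{Thm}\label{Thm:geom}
Let $C$ be a finitely generated $\Z_{\geqslant 0}$-graded Poisson algebra whose bracket has degree $-d<0$. Suppose that $X=(\Spec C)_{red}$ has finitely many symplectic leaves, and let $\Leaf$ be one of them.
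\begin{enumerate}
\item The normalization of $\overline{\Leaf}$ has symplectic singularities in the sense of \cite{Be}.
\item If $\dim C_0<\infty$, then the topological fundamental group of $\Leaf$ is finite.
\end{enumerate}
\end{Thm}

Part (1) is a converse, for graded algebras, to Kaledin's theorem that symplectic singularities have finitely many leaves, \cite{K1}. Part (2) answers the question on fundamental groups left open in \cite[Section 1.4]{L}. The example of $T^*\C^\times$ shows that it needs the condition on $C_0$.

In particular, let a reductive group $G$ act linearly on a symplectic vector space, with moment map $\mu$. The reduction $\mu^{-1}(0)/\!/G$ has finitely many leaves, \cite[Section 2.3]{L}. Hence {\it its normalization has symplectic singularities and its leaves have finite fundamental groups}. This is the case in which (FG) could not be verified in \cite{L}. Earlier results on these singularities cover quiver varieties, \cite{BS}, and torus actions and sufficiently large representations, \cite{HSS}.

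The second theorem uses neither (FG) nor positivity. Conical slices are defined in Section \ref{SS_compl}.

\begin{Thm}\label{Thm:ineq}
Let $\A$ be admissible and let $M\neq 0$ be an $\A$-module with annihilator $\I$. Assume that
\begin{itemize}
\item[(a)] $M$ is holonomic, or
\item[(b)] $\A$ has conical slices and satisfies {\rm (FL)}.
\end{itemize}
Then the following holds.
\begin{enumerate}
\item $\VA(\A/\I)$ is the smallest closed Poisson subvariety containing $\VA(M)$. Inequality (\ref{eq:B}) holds, and it is an equality in case {\rm (a)}.
\item If $M$ is simple, then $\VA(\A/\I)$ is the closure of a single leaf $\Leaf$, and every irreducible component of $\VA(M)$ meets $\Leaf$ in a nonempty coisotropic subvariety. So $\VA(M)$ is equi-dimensional in case {\rm (a)}.
\item If $M$ is holonomic and {\rm (FL)} holds, then $M$ has finite length.
\end{enumerate}
\end{Thm}

Thus the equality for holonomic modules needs neither (FG) nor (FL). Our last theorem establishes (b) for symplectic reflection algebras.

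\begin{Thm}\label{Thm:SRA}
Let $\Gamma\subset\operatorname{Sp}(V)$ be any finite subgroup, let $c$ be any parameter, and let $\A$ be $H_{1,c}$ or its spherical subalgebra. Then the regular $\A$-bimodule and all holonomic $\A$-modules have finite length, and every $\A$-module satisfies (\ref{eq:B}).
\end{Thm}

Property (FL) was proved in \cite{L} for rational Cherednik algebras and for wreath products, and is trivial when $H_{1,c}$ is simple. The remaining groups are left open in \cite[Remark 4.5]{L}, where the question about (\ref{eq:B}) is attributed to Etingof-Ginzburg and to Gordon. Our proof is uniform in $\Gamma$ and $c$.

Two limitations should be stated. We do not prove (FL) for all admissible algebras. Also, for non-holonomic modules outside case (b), our contribution is only that (FG) can be deleted from \cite[Theorem 1.1]{L} when $\A$ is positive. We do not reprove that theorem there, and one step of its proof does not apply to non-holonomic modules, see Section \ref{SS_example}. For this reason none of our proofs uses \cite[Theorems 1.1 and 1.2]{L}.

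Section \ref{S_alg} collects the facts on completions that we need. Theorems \ref{Thm:geom}, \ref{Thm:ineq} and \ref{Thm:SRA} are proved in Sections \ref{S_geom}, \ref{S_ineq} and \ref{S_SRA}, respectively. Section \ref{S_geom} is independent of the others.

\section{Algebras and their completions}\label{S_alg}
\subsection{General setting}\label{SS_gen}
Let $\A=\bigcup_{i\geqslant 0}\A_{\leqslant i}$ be a filtered algebra, let $A=\gr \A$, and let $C$ be the center of $A$. We require that $C$ be finitely generated and $A$ be a finite $C$-module. We also require, for some $d>0$, a linear map $\iota:C\rightarrow\A$ that lifts $C_i$ to $\A_{\leqslant i}$ and satisfies $[\iota(C_i),\A_{\leqslant j}]\subset\A_{\leqslant i+j-d}$. Commutators then give $C$ a Poisson bracket of degree $-d$. The algebra $\A$ is {\it admissible} if $X=(\Spec C)_{red}$ has finitely many leaves. This is the setting of \cite[Section 2.1]{L}.

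A subscript $\hbar$ denotes the Rees construction, for example $\A_\hbar=\bigoplus_i\A_{\leqslant i}\hbar^i$. The algebra $\A_\hbar$ has the grading derivation $\eu$ and the derivations $\delta_c=\hbar^{-d}[\hbar^i\iota(c),\cdot]$ for $c\in C_i$. An ideal is {\it saturated} if the quotient by it has no $\hbar$-torsion.

\subsection{Completions and slices}\label{SS_compl}
Let $x$ be a point of a leaf $\Leaf$ of dimension $2l$, and let $\p\subset C$ be the ideal of $\overline{\Leaf}$. Let $\A_\hbar^{\wedge_x}$ be the completion of $\A_\hbar$ at $x$. Let $W=\C[[u_1,\ldots,u_{2l},\hbar]]$ be the formal Weyl algebra, with the Moyal product and $[u_i,u_j]=\omega_{ij}\hbar^d$. We use the following results of Losev and of Etingof-Schedler; see \cite{ES} and its appendix, and \cite[Section 2.5 and the proof of Lemma 3.7]{L}.
\begin{itemize}
\item[(C1)] The algebra $\A_\hbar^{\wedge_x}$ is Noetherian and flat over $\A_\hbar$, and its one-sided ideals are closed. There is a decomposition
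\begin{equation}\label{eq:decomp}
\A_\hbar^{\wedge_x}\cong W\widehat{\otimes}_{\C[[\hbar]]}\underline{\A}_\hbar.
\end{equation}
\item[(C2)] Every saturated two-sided ideal $\J\subset\A_\hbar^{\wedge_x}$ equals $W\widehat{\otimes}\underline{\J}$ for a saturated ideal $\underline{\J}\subset\underline{\A}_\hbar$.
\item[(C3)] The $\C((\hbar))$-algebra $\underline{\A}_\hbar[\hbar^{-1}]$ has finitely many finite dimensional simple modules.
\end{itemize}
Taking centers modulo $\hbar$ in (\ref{eq:decomp}) gives $C^{\wedge_x}=\underline{C}[[u]]$ with $\underline{C}$ local. The $u_i$ restrict to formal coordinates on $\Leaf$, and the maximal ideal of $\underline{C}$ cuts out $\Leaf^{\wedge_x}$.

We call a saturated ideal $\J$ {\it cofinite} if $\underline{\A}_\hbar/\underline{\J}$ has finite rank over $\C[[\hbar]]$. Equivalently, a power of $\p$ annihilates $\A_\hbar^{\wedge_x}/(\J,\hbar)$.

We say that $\A$ has {\it conical slices} if, for every $x$, one can choose (\ref{eq:decomp}) with $\underline{\A}_\hbar=\prod_{i\geqslant 0}\Sl_{\leqslant i}\hbar^i$ for a positive admissible algebra $\Sl$ with the same $d$. We call $\Sl$ a {\it slice algebra}. The classical form of this condition is the subject of Kaledin's conjecture; see \cite{NO,XZG} for recent work, which we do not use.

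\subsection{Symplectic reflection algebras}\label{SS_SRA}
Let $(V,\omega)$ be a symplectic vector space and $\Gamma\subset\operatorname{Sp}(V)$ a finite group. For $s\in\Gamma$ with $\operatorname{rk}(s-1)=2$, let $\omega_s$ be the pullback of $\omega$ under the projection $V\rightarrow\operatorname{im}(s-1)$ with kernel $V^s$. Let $c$ be a conjugation invariant function on the set of such $s$. The algebra $H_{1,c}$ is the quotient of $T(V)\#\Gamma$ by the relations
$$[u,v]=\omega(u,v)+\sum_s c(s)\omega_s(u,v)s,\qquad u,v\in V.$$
One has $\gr H_{1,c}=S(V)\#\Gamma$ by \cite[Theorem 1.3]{EG}. Both $H_{1,c}$ and the spherical subalgebra $eH_{1,c}e$, where $e\in\C\Gamma$ is the trivial idempotent, are positive admissible algebras with $d=2$.

By \cite[Theorem 1.2.1]{L2}, $H_{1,c}$ has conical slices. At the image of $b\in V^*$, the slice algebra is the algebra of matrices of size $|\Gamma/\Gamma_b|$ over a symplectic reflection algebra for the stabilizer $\Gamma_b$ acting on $(V^{\Gamma_b})^\perp$.

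\section{Singularities of leaf closures}\label{S_geom}
\subsection{Reduction to canonical singularities}
Fix $d>0$. Let $\mathcal{P}$ be the class of normal irreducible affine Poisson varieties $X$ such that
\begin{itemize}
\item $\C[X]$ is $\Z_{\geqslant 0}$-graded and the bracket has degree $-d$,
\item every irreducible closed Poisson subvariety of $X$, including $X$ itself, is generically symplectic.
\end{itemize}
Poisson brackets extend to normalizations, \cite{K2}, and so do non-negative gradings. The second condition passes to normalizations too, since a finite surjective morphism of varieties is generically \'etale. So if $X\in\mathcal{P}$ and $Z\subset X$ is an irreducible closed $\C^\times$-stable Poisson subvariety, then the normalization $Z^\nu$ lies in $\mathcal{P}$.

The smooth locus of $X\in\mathcal{P}$ is symplectic. Indeed, a component of the degeneracy divisor would be a Poisson subvariety of odd dimension. Let $\omega$ be the symplectic form, let $\dim X=2n$, and put $\Omega=\omega^n$. Then $\Omega$ trivializes $K_X$ and is killed by Hamiltonian vector fields. By the {\it weight} of a form we mean its eigenvalue for the Lie derivative along the Euler field $\eu$. The weight of $\Omega$ is $nd$.

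\begin{Prop}\label{Prop:can}
Every $X\in\mathcal{P}$ has canonical singularities.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:geom}, given Proposition \ref{Prop:can}]
The irreducible closed Poisson subvarieties of $X$ are the leaf closures. The connected group $\C^\times$ permutes this finite set, so it preserves each of them. Hence $\overline{\Leaf}^\nu\in\mathcal{P}$. It has canonical singularities and trivial canonical class, so it is rational Gorenstein. By Namikawa's theorem, \cite{N1}, a rational Gorenstein variety with symplectic smooth locus has symplectic singularities. This proves (1).

If $\dim C_0<\infty$, then $\C^\times$ contracts $\overline{\Leaf}^\nu$ to a point. The fundamental group of its smooth locus is then the regional fundamental group at this point. The regional fundamental group of a klt singularity is finite, \cite{Br}; the finiteness of the algebraic fundamental group needed for (FG) is already in \cite{N2}. Finally, $\Leaf$ is open in the smooth locus with complement of codimension at least $2$, so it has the same fundamental group.
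\end{proof}

We prove Proposition \ref{Prop:can} by induction on $\dim X$. For isolated singularities, an argument with the weight of $\Omega$ is classical (the Flenner-Watanabe criterion, used in \cite{HSS}). In general we compare this weight with the weight of the volume form on a smaller leaf.

\subsection{Forms on exceptional divisors}
We start with a standard fact.

\begin{Lem}\label{Lem:inv}
Let $F$ be a connected smooth projective variety and $\Delta_F$ a reduced simple normal crossing divisor. Vector fields tangent to $\Delta_F$ act by zero on $H^0(F,j(K_F+\Delta_F))$ for all $j>0$.
\end{Lem}
\begin{proof}
We must show that the connected algebraic group $\operatorname{Aut}^\circ(F,\Delta_F)$ acts trivially. Abelian varieties have no nontrivial linear representations. So, by Chevalley's structure theorem, it suffices to treat a subgroup $T$ isomorphic to $\mathbb{G}_a$ or $\mathbb{G}_m$. Some open subset of $F\setminus\Delta_F$ is equivariantly isomorphic to $T\times U$. On a general orbit, a section of $j(K_F+\Delta_F)$ gives a regular $j$-canonical form on $T$ with poles of order at most $j$ on $\mathbb{P}^1\setminus T$. Such a form is zero for $\mathbb{G}_a$ and is a multiple of $(dt/t)^j$ for $\mathbb{G}_m$. In both cases it is invariant.
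\end{proof}

Let $X\in\mathcal{P}$. Take a functorial projective resolution $\tilde{X}\rightarrow X$ with reduced simple normal crossing exceptional divisor $\tilde{E}$. Every vector field on $X$ lifts to a vector field on $\tilde{X}$ tangent to $\tilde{E}$, \cite[Section 4]{GKK}. So vector fields act on
$$R_j:=H^0(\tilde{X},j(K_{\tilde{X}}+\tilde{E}))\subset\C[X]\,\Omega^{j}.$$
Since the grading is non-negative,
\begin{equation}\label{eq:weights}
R_j\text{ is spanned by forms of weight at least }jnd.
\end{equation}

Let $D$ be a component of $\tilde{E}$ and put $\Delta=(\tilde{E}-D)|_D$. The residue maps $\Res:R_j\rightarrow H^0(D,j(K_D+\Delta))$ are multiplicative and commute with Lie derivatives. The image $Z$ of $D$ in $X$ is preserved by all vector fields. Hence $Z^\nu\in\mathcal{P}$, and $\dim Z=2l<2n$. Let $\Theta$ be the top power of the symplectic form of $Z^\nu$. It has weight $ld$. By the inductive assumption, $\Theta$ is regular on a resolution of $Z$.

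\begin{Lem}\label{Lem:triv}
There exist an irreducible affine variety $Z'$ \'etale over the smooth locus of $Z$, a pair $(F,\Delta_F)$ as in Lemma \ref{Lem:inv}, and an isomorphism over $Z'$ between $(F,\Delta_F)\times Z'$ and a connected component of $(D,\Delta)\times_Z Z'$.
\end{Lem}
\begin{proof}
Over a dense smooth open subset $Z^\circ\subset Z$, the pair $(D,\Delta)$ is a smooth projective family of simple normal crossing pairs. Hamiltonian vector fields span the tangent spaces of $Z^\circ$ and lift to this family. Their flows identify nearby fibers. So all fibers are isomorphic, algebraically by GAGA. The scheme of isomorphisms between the constant family and $(D,\Delta)|_{Z^\circ}$ therefore surjects onto $Z^\circ$. It has countably many components of finite type, so one of them is dominant. For $Z'$ take an \'etale multisection of this component.
\end{proof}

The morphism $F\times Z'\rightarrow D$ is \'etale and dominant. We use it to pull back forms and vector fields.

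\begin{Lem}\label{Lem:flat}
Let $U\subset R_j$ be a subspace stable under Hamiltonian vector fields, with $\Res U\neq 0$. Then the $\C(Z')$-span of $\Res U$ contains a nonzero form $s=s_F\boxtimes\Theta^j$ with $s_F\in H^0(F,j(K_F+\Delta_F))$. This form is killed by Hamiltonian vector fields and has weight $jld$.
\end{Lem}
\begin{proof}
The span is a subspace of $H^0(F,j(K_F+\Delta_F))\otimes\C(Z')\Theta^j$. Let $\xi$ be a vector field on $X$. Its lift to $F\times Z'$ is the sum of its lift to $Z'$ and a $\C[Z']$-linear combination of vector fields on $F$ tangent to $\Delta_F$. By Lemma \ref{Lem:inv},
$$L_\xi(s_F\boxtimes h\Theta^j)=s_F\boxtimes L_\xi(h\Theta^j),\qquad h\in\C(Z').$$
This gives the last assertion. It also shows that Hamiltonian vector fields act on our span by differentiating the coefficients $h$. These fields span all derivations of $\C(Z')$. So the reduced echelon basis of the span has constant coefficients.
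\end{proof}

\subsection{Proof of Proposition \ref{Prop:can}}
{\it Step 1}. Suppose that $X$ is log canonical but not canonical. Since $K_X$ is Cartier, $\Omega$ lies in $R_1$ and has a nonzero residue on some component $D$. Lemma \ref{Lem:flat} for $U=\C\Omega$ gives $\Res\Omega=hs$ with $h\in\C(Z')$. Hamiltonian vector fields kill $h$, so $h$ is constant. Comparing weights gives $nd=ld$, a contradiction.

{\it Step 2}. Now suppose that $X$ is not log canonical. By Odaka and Xu, \cite[Theorem 1.1]{OX}, a normal variety with $\mathbb{Q}$-Cartier canonical class has a log canonical modification, obtained as the log canonical model of $(\tilde{X},\tilde{E})$ over $X$. Thus there are a normal variety $Y$, projective over $X$, and a birational contraction $\tilde{X}\dashrightarrow Y$ over $X$ with the following properties. If $E$ is the reduced exceptional divisor of $Y\rightarrow X$, then $(Y,E)$ is log canonical, $K_Y+E$ is ample over $X$, and $H^0(Y,j(K_Y+E))=R_j$.

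We have $E\neq 0$. Otherwise $K_Y$ would be both trivial and relatively ample, forcing $Y=X$. Let $Q$ be the normalization of a component of $E$, and let $D$ be the component of $\tilde{E}$ birational to $Q$.

Choose a sufficiently divisible $j$, so that $\mathcal{M}=\mathcal{O}_Y(j(K_Y+E))$ is a very ample line bundle. By adjunction, \cite[Section 4.1]{Ko}, the residue identifies $\mathcal{M}|_Q$ with $\mathcal{O}_Q(j(K_Q+B))$, where the different $B$ is effective. In particular $\Res R_j\neq 0$. Let $s=s_F\boxtimes\Theta^j$ be given by Lemma \ref{Lem:flat} for $U=R_j$. Let $Q'$ be the normalization of $Q$ in the finite extension $\C(F\times Z')$ of $\C(Q)$.

{\it Step 3}. We claim that $s$ is a regular section of the pullback of $\mathcal{M}$ to $Q'$. We check this at the generic point of a prime divisor $P'\subset Q'$. Let $P\subset Q$ be its image.

If $P$ dominates $Z$, then all elements of $\C(Z')$ are regular at $P'$. Since $s$ is a $\C(Z')$-linear combination of restrictions of sections of $\mathcal{M}$, it is regular.

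Suppose that $P$ does not dominate $Z$. Let $t$ be a local equation of $P$ and $\sigma$ a local generator of $K_Q$. The rational map from $Q$ to a resolution of $Z$ is defined at the generic point of $P$, and sends $P$ to a proper subvariety. So the $2l$-form $\Theta$ on $Q$ is regular at $P$ and restricts to zero on $P$. This means that $\Theta\in t\,\Omega^{2l}_Q(\log P)$, and therefore $\Theta\in t\,\Omega^{2l}_{Q'}(\log P')$.

The rational map $Q'\dashrightarrow F$ is defined at the generic point of $P'$. Locally $s_F=g\eta^j$, where $g$ is regular and $\eta$ is a logarithmic top form on $F$. The pullback of $\eta$ is logarithmic along $P'$. Hence $\eta\wedge\Theta\in t\,\mathcal{O}_{Q'}(K_{Q'}+P')$. The pullback of $\sigma/t$ generates $\mathcal{O}_{Q'}(K_{Q'}+P')$, so $s=g(\eta\wedge\Theta)^j$ is a regular multiple of $\sigma^j$. As $B$ is effective, $\sigma^j$ is a regular local section of $\mathcal{M}|_Q$. The claim follows.

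{\it Step 4}. The morphism $Q'\rightarrow Y$ is finite and $\mathcal{M}$ is ample. So the section ring of $\mathcal{M}$ on $Q'$ is integral over the image of $\bigoplus_k R_{jk}$. We get an equation of pluricanonical forms
$$s^m+a_1s^{m-1}+\ldots+a_m=0,\qquad a_i\in\Res R_{ji}.$$
The form $s^m$ has weight $mjld$. By (\ref{eq:weights}) and $n>l$, all other terms are sums of forms of strictly larger weight. Hence $s^m=0$, a contradiction. \qed

\section{Bernstein inequality}\label{S_ineq}
As in \cite{L}, we first find a cofinite ideal in a completion and then pass to an ideal of $\A$. Both steps need new arguments.

\subsection{From cofinite ideals to ideals of $\A$}
The next result replaces \cite[Proposition 3.8]{L}, which assumes (FG). We avoid monodromy by moving $x$ to the generic point of its leaf.

\begin{Prop}\label{Prop:ideal}
Let $x\in\Leaf$ and let $\J\subset\A_\hbar^{\wedge_x}$ be cofinite. Then there is an ideal $\I'\subset\A$ such that $\VA(\A/\I')\subset\overline{\Leaf}$ and the image of $\I'_\hbar$ lies in $\J$.
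\end{Prop}
\begin{proof}
{\it Step 1}. Write $\C[\Leaf^{\wedge_x}]=\C[[t_1,\ldots,t_{2l}]]$, where $t_i$ is the restriction of $u_i$. Let $\F$ be an algebraic closure of its fraction field. The inclusion $\C(\Leaf)\subset\F$ is a point $\eta\in\Leaf(\F)$. Let $\hat{\A}$ be the completion of $\F\otimes\A_\hbar$ at $\eta$. Since $\F\cong\C$ as abstract fields, Section \ref{SS_compl} applies to $\hat{\A}$.

Put $\underline{T}=\underline{\A}_\hbar/\underline{\J}$ and let $W_\F$ be the formal Weyl algebra over $\F$. The shift $f(u)\mapsto f(t+u)$ is an injective homomorphism $W\rightarrow W_\F$. It gives
$$\A_\hbar\rightarrow\A_\hbar^{\wedge_x}/\J=W\otimes_{\C[[\hbar]]}\underline{T}\hookrightarrow T:=W_\F\otimes_{\C[[\hbar]]}\underline{T}.$$
The maximal ideal of $\underline{C}$ generates a nilpotent ideal of $T/\hbar T$. Modulo this ideal, $c\in C$ is sent to $c|_{\Leaf}(t+u)$. Hence the homomorphism extends continuously to $\hat{\A}\rightarrow T$, and a power of $\p$ kills $T/\hbar T$.

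Choose $z_1,\ldots,z_{2l}\in C$ that restrict to \'etale coordinates on $\Leaf$ at $x$. The series $z_i|_{\Leaf}(t+u)-z_i(\eta)$ generate the maximal ideal of $\F[[u]]$, so $T$ is a finite $\hat{\A}$-module. By the Artin-Rees lemma for $\hbar$, the kernel $\J'$ of $\hat{\A}\rightarrow T$ is cofinite. The ideals $\J$ and $\J'$ have the same preimage in $\A_\hbar$.

{\it Step 2}. By (C3), $\hat{\A}$ has finitely many maximal proper cofinite ideals. Their intersection $\Rad$ is cofinite. Also $\Rad^r\subset\J'$ for some $r$, because the radical of a finite dimensional algebra is nilpotent.

The group $G=\operatorname{Aut}(\F/\C(\Leaf))$ acts on $\hat{\A}$ and preserves $\Rad$. So does any $\C$-linear derivation $\delta$ with $\delta\hbar\in\C\hbar$. To see this we borrow a device from \cite[Lemma 3.7]{L}. The automorphisms $\exp(a\hbar\delta)$, $a\in\C$, are the identity modulo $\hbar$. They permute the cofinite ideals and thus preserve $\Rad$. Taking the coefficient of $a$ modulo each power of $\hbar$ gives $\hbar\delta(\Rad)\subset\Rad$, and $\Rad$ is saturated.

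This applies to $\eu$, to the $\delta_c$, and to derivations $\partial_i$ of $\F$ chosen so that $\partial_i(z_j(\eta))=\delta_{ij}$.

{\it Step 3}. Put $P=\hat{\A}/(\Rad,\hbar)$. This is a module over the local ring $C_\p$. Call an element {\it invariant} if it is fixed by $G$ and killed by all $\partial_i$. We claim that the $C_\p$-module $B\subset P$ of invariant elements has finite length.

As $\p$ is nilpotent on $P$, it is enough to show that the invariants of each $P_m=\p^mP/\p^{m+1}P$ have finite dimension over $\C(\Leaf)$. This module is finite over $\F[[s_1,\ldots,s_{2l}]]$, where $s_i=z_i(\eta)\otimes 1-1\otimes z_i$. The operator $\sum s_i\partial_i$ acts on $(s)^kP_m/(s)^{k+1}P_m$ by $k$. So the invariants of $P_m$ embed into $(P_m/(s)P_m)^G$. Since $\F^G=\C(\Leaf)$, the dimension of the latter over $\C(\Leaf)$ is at most $\dim_\F P_m/(s)P_m$. The claim is proved.

{\it Step 4}. Let $\K_k\subset\A_\hbar$ be the preimage of $\Rad+\hbar^k\hat{\A}$. It is a graded ideal by Step 2. Division by $\hbar^k$ identifies $\K_k/\K_{k+1}$ with a finitely generated $C$-submodule $B_k\subset B$ stable under the $\delta_c$. We have $B_k\subset B_{k+1}$, and we claim that this chain stabilizes.

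By Step 3, there is $k_1$ such that $(B_k/B_{k_1})_\p=0$ for all $k\geqslant k_1$. The annihilator of $B_k/B_{k_1}$ is a Poisson ideal, so this quotient is supported on $\partial\Leaf=\overline{\Leaf}\setminus\Leaf$. No nonzero element of $B$ is supported on $\partial\Leaf$. Hence all $B_k$ embed compatibly into $H^0(X\setminus\partial\Leaf,B_{k_1})$. This $C$-module is finitely generated. Indeed, $B_{k_1}$ has a finite filtration by finitely generated torsion free $\C[\overline{\Leaf}]$-modules, and $\partial\Leaf$ has codimension at least $2$ in $\overline{\Leaf}$. So $B_k=B_{k_0}$ for some $k_0$ and all $k\geqslant k_0$.

{\it Step 5}. Let $\K=\bigcap_k\K_k$, the preimage of $\Rad$. It is the Rees ideal of an ideal $\I''\subset\A$. An element of $\K_k$ of degree $m$ gives an element of $B_k$ on which $\eu$ acts by $m-k$. The eigenvalues of $\eu$ on $B_{k_0}$ are at least $-k_0$. So $\K_k$ and $\K$ agree in degrees $m<k-k_0$.

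For $k\geqslant k_0$ the equality $B_{k+1}=B_k$ says that $\K_{k+1}=\hbar\K_k+\K_{k+2}$. Iterating, we get $\K_{k_0+1}=\hbar\K_{k_0}+\K$. As $\hbar^{k_0}\in\K_{k_0}$, the module $\K_{k_0}/\K$ is the Rees module of a good filtration on $\A/\I''$. Its associated graded is $B_{k_0}$, so $\VA(\A/\I'')\subset\overline{\Leaf}$. The ideal $\I'=(\I'')^r$ has the required properties.
\end{proof}

\subsection{Finite length and slice algebras}
\begin{Lem}\label{Lem:smallest}
Let $\Sl$ be an admissible algebra with a smallest ideal $I$ of finite codimension. Then $I^2=I$, and $I$ kills every finite dimensional representation of $\Sl$ over any field containing $\C$.
\end{Lem}
\begin{proof}
Since $\Sl$ is Noetherian, $I^2$ has finite codimension. A representation is defined over a finitely generated $\C$-domain, and $I$ kills its specializations at all closed points.
\end{proof}

\begin{Prop}\label{Prop:FL}
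Suppose that $\A$ has conical slices. Then {\rm (FL)} holds if and only if every slice algebra has a smallest ideal of finite codimension.
\end{Prop}
\begin{proof}
Assume (FL). Let $x\in\Leaf$, and let $\I_\Leaf$ be the smallest ideal with $\VA(\A/\I_\Leaf)\subset\overline{\Leaf}$. An ideal $I$ of finite codimension in the slice algebra $\Sl$ gives the cofinite ideal $I_\hbar\A_\hbar^{\wedge_x}$. By Proposition \ref{Prop:ideal}, the latter contains the image of $(\I_\Leaf)_\hbar$. So the finite $\C[[u]]$-module $(\gr(\A/\I_\Leaf))^{\wedge_x}$ surjects onto $\C[[u]]\otimes\gr(\Sl/I)$. This bounds the codimension of $I$, so a smallest $I$ exists.

Conversely, let $\I_1\supset\I_2\supset\ldots$ be ideals of $\A$. The sets $Z_i=\bigcup_{j>i}\VA(\I_i/\I_j)$ form a descending chain of closed unions of leaves. Dropping finitely many terms, we may assume that they all equal $Z$. We must show that $Z$ is empty.

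Otherwise pick $x$ in a leaf that is open in $Z$. Let $I$ be the smallest ideal of finite codimension in the slice algebra at $x$. By (C2), the completion of $(\I_j)_\hbar$ has the form $W\widehat{\otimes}\underline{\I}_j$. By the choice of $x$, each $\underline{\I}_1/\underline{\I}_j$ is free of finite rank over $\C[[\hbar]]$. By Lemma \ref{Lem:smallest} it is killed by $I_\hbar$. So its rank is at most $\operatorname{codim}I$ times the number of generators of the left ideal $\underline{\I}_1$. Hence the chain $\underline{\I}_j$ stabilizes, and $x\notin Z_j$ for large $j$. This is a contradiction.
\end{proof}

\subsection{Completions of modules}\label{SS_modules}
Let $Y$ be an irreducible component of $\VA(M)$, and let $\Leaf$ be the leaf containing a dense subset of $Y$. Pick $x\in Y\cap\Leaf$ that is a smooth point of $\VA(M)$. Put $N=\A_\hbar^{\wedge_x}\otimes_{\A_\hbar}M_\hbar$.

The module $N$ has no $\hbar$-torsion, and $N/\hbar N$ has support $Y^{\wedge_x}\subset\Leaf^{\wedge_x}$. So $N$ is finitely generated over $W$. As observed in \cite[Corollary 3.4]{L}, Gabber's theorem \cite{Ga} then shows that $Y\cap\Leaf$ is coisotropic.

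Call a $W$-submodule $N_1\subset N$ {\it negligible} if $N_1/\hbar N_1$ vanishes at the generic point of $Y^{\wedge_x}$. By the Artin-Rees lemma, this holds if and only if the image of $N_1$ in each $N/\hbar^kN$ vanishes there. In particular, submodules of negligible modules are negligible.

\begin{Lem}\label{Lem:hol}
If $M$ is holonomic, then the annihilator of $N$ is cofinite.
\end{Lem}
\begin{proof}
Since $T_xY$ is isotropic, we can choose linear Darboux generators $p_i,q_i$ of $W$ so that $q_1,\ldots,q_l$ define a closed embedding of $Y^{\wedge_x}$. Then $N$ is finite over the commutative subalgebra $P=\C[[q,\hbar]]$. The operators $\hbar^{-d}p_i$ define a connection on the $P[\hbar^{-1}]$-module $N[\hbar^{-1}]$.

A nonzero ideal of $P[\hbar^{-1}]$ stable under all $\partial/\partial q_i$ is the unit ideal. Indeed, its intersection with $P$ reduces modulo $\hbar$ to a nonzero stable ideal of $\C[[q]]$. Apply this to the annihilator of the torsion submodule, and to the ideal of denominators of a constant. We find that $N$ is torsion free over $P$, and that the field of constants of $\operatorname{Frac}P$ is $\C((\hbar))$.

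So $\operatorname{End}_W(N)$ embeds into the space of horizontal endomorphisms of $\operatorname{Frac}(P)\otimes_P N$, which is finite dimensional over $\C((\hbar))$. Hence the image of $\underline{\A}_\hbar$ in $\operatorname{End}_W(N)$ has finite rank.
\end{proof}

For a non-holonomic module, $\operatorname{End}_W(N)$ may have infinite rank. Here we use traces, in the spirit of \cite{Ga}.

\begin{Lem}\label{Lem:con}
Suppose that $\A$ has conical slices and that the slice algebra $\Sl$ at $x$ has a smallest ideal $I$ of finite codimension. Then $I_\hbar N$ is negligible.
\end{Lem}
\begin{proof}
{\it Step 1}. Let $O$ be the local ring of $\C[[u]]$ at the generic point of $Y^{\wedge_x}$. The elements of $W/\hbar^kW$ that become units in $O$ form an Ore set, since all inner derivations are nilpotent. Localize $W/\hbar^kW$ and $N/\hbar^kN$ and pass to the limit over $k$. This gives an $\hbar$-adically complete Noetherian algebra $W'$ with $W'/(\hbar^d)=O[\hbar]/(\hbar^d)$, and a finite $W'$-module $\Lambda$ without $\hbar$-torsion. The $O$-module $\Lambda/\hbar\Lambda$ has finite length $\mu$.

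The algebra $\Sl$ acts on $\Lambda[\hbar^{-1}]$ by $W'$-linear maps, and $\hbar^j\Sl_{\leqslant j}\Lambda\subset\Lambda$. We must show that $I$ acts by zero.

When fractional powers of $\hbar$ occur, we extend scalars to $\C[t]$, where $t$ is a suitable root of $\hbar$. A {\it lattice} is a finitely generated $W'[t]$-submodule $\Lambda'$ that spans $\Lambda[t^{\pm 1}]$. The length of $\Lambda'/t\Lambda'$ is $\mu$ for every lattice. Call a rational number $\rho>0$ {\it bounded} if
$$\Lambda_\rho:=\sum_j\hbar^{\rho j}\Sl_{\leqslant j}\Lambda[t]$$
is a lattice. The number $1$ is bounded, and so is any rational number larger than a bounded one. The Rees algebra $\Sl_\tau$ acts on $\Lambda_\rho$ with $\tau=\hbar^\rho$. So $S=\gr\Sl$ acts on $\Lambda_\rho/\hbar^\epsilon\Lambda_\rho$ for $0<\epsilon\leqslant\rho$.

Fix finitely many homogeneous generators of $\Sl_\tau$, of degrees at most $w$. We observe the following.
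\begin{itemize}
\item[($*$)] If $\rho$ is bounded and $S_j$ kills $\Lambda_\rho/\hbar^\epsilon\Lambda_\rho$ for all $j\geqslant j_1\geqslant 1$, then $\rho-\epsilon/(j_1+w)$ is bounded.
\end{itemize}
Indeed, a word of degree $j$ in the generators contains $k=\lfloor j/(j_1+w)\rfloor$ disjoint subwords of degree at least $j_1$. So it maps $\Lambda_\rho$ into $\hbar^{k\epsilon}\Lambda_\rho$.

Central elements of $S$ of positive degree vanish on $\Leaf^{\wedge_x}$, so they act nilpotently on $N/\hbar N$. Thus ($*$) applies with $\rho=\epsilon=1$, and some $\rho<1$ is bounded.

{\it Step 2}. We show that every rational $\rho>0$ is bounded. Let $\rho<1$ be bounded, and let $\kappa\supset\C$ be a coefficient field of the completion of $O$. Then $\Lambda_\rho/\hbar^d\Lambda_\rho$ is free of rank $\mu$ over $\kappa[t]/(\hbar^d)$, and $\Sl_\tau$ acts on it linearly.

Let $Z$ be the center of $S$. For homogeneous $f,g\in Z$, their lifts to $\Sl_\tau$ given by $\iota$ have commutator $\tau^dh$, where $h$ lifts $\{f,g\}$. So $\tau^d\tr h=0$, that is, $\tr h$ is divisible by $\hbar^{d(1-\rho)}$. Put $\epsilon_0=\min(\rho,d(1-\rho))$. Then $\{Z,Z\}$ acts on $\Lambda_\rho/\hbar^{\epsilon_0}\Lambda_\rho$ with trace zero.

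Let $\n$ be the nilradical of $Z$, with $\n^e=0$. If a $\mu\times\mu$ matrix $a$ over a commutative ring has $a^e=0$, then $(\tr a)^{\mu e}=0$, as one sees from its action as a derivation on the top exterior power. So $\{Z,Z\}+\n$ acts with trace zero on $\Lambda_\rho/\hbar^\epsilon\Lambda_\rho$, where $\epsilon=\epsilon_0/(\mu e)$.

The space $Z/(\{Z,Z\}+\n)$ is finite dimensional because there are finitely many leaves, \cite{ES}. So it vanishes in degrees at least $j_0$, for some $j_0\geqslant 1$. If $f\in Z$ is homogeneous of positive degree, all positive powers of $f^{j_0}$ have trace zero on $\Lambda_\rho/\hbar^\epsilon\Lambda_\rho$. By Newton's identities and the Cayley-Hamilton theorem, $f^{j_0\mu}$ acts by zero. These elements generate an ideal of finite codimension in $S$.

Therefore ($*$) applies with a number $j_1$ independent of $\rho$. As $\epsilon$ is bounded away from $0$ on compact subsets of $(0,1)$, the infimum of the bounded numbers is $0$.

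{\it Step 3}. We bound $\Lambda_\rho$ independently of $\rho$. Let $\Lambda^{(m)}$ be the sum of the images of $\Lambda[t]$ under words of length at most $m$ in the generators of $\Sl_\tau$. The chain $\Lambda^{(m)}+t\Lambda_\rho$ increases strictly until it reaches $\Lambda_\rho$. So it reaches $\Lambda_\rho$ by $m=\mu$. Nakayama's lemma gives $\Lambda_\rho=\Lambda^{(\mu)}\subset\hbar^{-\mu w}\Lambda[t]$. Taking $\rho=1/j$, we get $\Sl_{\leqslant j}\Lambda\subset\hbar^{-\mu w-1}\Lambda$ for every $j$.

Thus $\Lambda'=\Sl\Lambda$ is a lattice, and $\Lambda'/\hbar\Lambda'$ is a finite dimensional representation of $\Sl$ over $\kappa$. By Lemma \ref{Lem:smallest}, $I\Lambda'\subset\hbar\Lambda'$ and $I=I^k$ for all $k$. So $I\Lambda'\subset\bigcap_k\hbar^k\Lambda'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:ineq}}
{\it Step 1}. Suppose that a component $Y$ of $\VA(M)$ is contained in $\VA(M')$ for every nonzero submodule $M'\subset M$. Take $\Leaf,x,N$ as in Section \ref{SS_modules}. We claim that $\VA(\A/\I)=\overline{\Leaf}$.

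There is a cofinite ideal $\J$ with $\J N$ negligible. In case (a) this is Lemma \ref{Lem:hol}. In case (b) take $\J=I_\hbar\A_\hbar^{\wedge_x}$ and use Proposition \ref{Prop:FL} and Lemma \ref{Lem:con}.

Let $\I'$ be as in Proposition \ref{Prop:ideal}. Then $\I'_\hbar M_\hbar$ is the Rees module of a good filtration on $\I'M$. By flatness its completion embeds into $\J N$, so it is negligible. Hence $Y\not\subset\VA(\I'M)$, which forces $\I'M=0$. So $\VA(\A/\I)\subset\overline{\Leaf}$. Equality holds because $\VA(\A/\I)$ is a closed Poisson subvariety containing $Y$.

Since $Y\cap\Leaf$ is coisotropic, $2\dim Y\geqslant\dim\Leaf$, with equality when $M$ is holonomic. If $M$ is simple, this step applies to every component $Y$, and (2) follows.

{\it Step 2}. The {\it multiplicity} of a module is the sum of the generic lengths of its associated graded along the components of top dimension. Among the nonzero submodules of $M$, choose one of least dimension and then of least multiplicity. It satisfies the assumption of Step 1 for each of its components of top dimension.

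Since $M$ is Noetherian, it has a finite filtration whose quotients $M_i$ are all of this kind. Step 1 gives leaves $\Leaf_i$ meeting $\VA(M_i)$ such that $\VA(\A/\Ann M_i)=\overline{\Leaf}_i$ and $2\dim\VA(M_i)\geqslant\dim\Leaf_i$, with equality in case (a). The ideal $\I$ lies between a product and the intersection of the ideals $\Ann M_i$. Hence $\VA(\A/\I)=\bigcup_i\overline{\Leaf}_i$, while $\VA(M)=\bigcup_i\VA(M_i)$. This proves (1).

{\it Step 3}. We deduce (3) in the manner of \cite{L}, by induction on $k=\dim\VA(M)$. By (FL), there is a smallest ideal $\I'$ with $\dim\VA(\A/\I')<2k$; for $k=0$ it is $\A$. By (1), the holonomic modules of dimension less than $k$ are exactly the holonomic modules killed by $\I'$.

Let $M_1\supset M_2\supset\ldots$ be submodules of $M$. The multiplicities along $k$-dimensional components stabilize. So for some $i$, all $M_i/M_j$ with $j>i$ have dimension less than $k$. They are therefore quotients of $M_i/\I'M_i$, which has finite length by induction. So the chain stabilizes, and $M$ is both Artinian and Noetherian. \qed

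\subsection{Case of non-holonomic simple modules}\label{SS_example}
We explain why Lemma \ref{Lem:con} is needed even for simple modules. The argument in \cite[Section 3.1]{L} rests on Corollary 3.2 there. It says that, for simple $M$, every nonzero quotient of $N[\hbar^{-1}]$ has the full support $Y^{\wedge_x}$. This can fail when $M$ is not holonomic.

Let $\A$ be the Weyl algebra of $\C^4$ and let $a\in\A$ be a very general element of degree $4$. Then $M=\A/\A a$ is simple, \cite{BL}, and $\VA(M)$ is a hypersurface defined by the reduced symbol of $a$. At a smooth point of $\VA(M)$, the element $\hbar^4a$ can be taken as a Darboux generator $p_1$ of $W$. So $N=W/Wp_1$. It has the quotient $W/(Wp_1+Wp_2)$, which has no $\hbar$-torsion and has $2$-dimensional support.

This example concerns only the proof of \cite[Theorem 1.1]{L}. We know of no counterexample to its statement.

\section{Proof of Theorem \ref{Thm:SRA}}\label{S_SRA}
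Put $H=H_{1,c}$, $n=\dim V$ and $m=|\Gamma|$. As noted in \cite[Remark 4.5]{L}, the issue is to find a smallest ideal of finite codimension in $H$. We bound the dimensions of finite dimensional cyclic modules by comparing two facts about their characters. Call $g\in\Gamma$ {\it elliptic} if $V^g=0$.

\subsection{Characters of elliptic elements}
The first fact is known from the study of traces on $H$, see \cite{KT}. We include its short proof.

\begin{Lem}\label{Lem:elliptic}
There are $a_g\in\C$ such that $1\equiv\sum_{g\ \mathrm{elliptic}}a_g\,g$ modulo $[H,H]$.
\end{Lem}
\begin{proof}
We show that every $g\in\Gamma$ is congruent to a combination of elliptic elements, by induction on $\dim V^g$. If $V^g\neq 0$, pick $u,v\in V^g$ with $\omega(u,v)=1$. Then
$$[u,vg]=g+\sum_s c(s)\omega_s(u,v)\,sg.$$
Suppose that $\omega_s(u,v)\neq 0$. Then $V^g$ projects onto $\operatorname{im}(s-1)$, so $V^g+V^s=V$. If $sgy=y$, then $(g-1)y=(s^{-1}-1)y$ lies in $(V^g)^\perp\cap(V^s)^\perp=0$. Hence $V^{sg}=V^g\cap V^s$ is strictly smaller than $V^g$.
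\end{proof}

The second fact is that elliptic elements have small traces on large cyclic modules.

\begin{Lem}\label{Lem:staircase}
Let $N$ be a finite dimensional cyclic $H$-module, let $g$ be elliptic, and let $R$ be a positive multiple of $m$. Then
$$|\tr_N g|\leqslant mR^n+\frac{nm}{R}\dim N.$$
\end{Lem}
\begin{proof}
Filter $N=Hv$ by the subspaces $H_{\leqslant i}v$. Then $\gr N$ is isomorphic to $N$ as a $\Gamma$-module and is generated over $S(V)$ by $\C\Gamma v$. Choose bases of $g$-eigenvectors $x_1,\ldots,x_n$ of $V$ and $v_1,\ldots,v_r$ of $\C\Gamma v$, where $r\leqslant m$. The eigenvalues $\zeta_i$ of the $x_i$ satisfy $\zeta_i^m=1$ and $\zeta_i\neq 1$.

The standard monomials for a monomial order give a basis $x^\alpha v_j$, $\alpha\in\Sigma_j$, of $\gr N$. Each $\Sigma_j\subset\Z_{\geqslant 0}^n$ is a finite set closed under decreasing coordinates, and $\sum_j|\Sigma_j|=\dim N$. So it suffices to prove, for any such set $\Sigma$, that
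$$\Big|\sum_{\alpha\in\Sigma}\zeta^\alpha\Big|\leqslant R^n+\frac{nm}{R}|\Sigma|.$$

Tile $\Z_{\geqslant 0}^n$ by the cubes $m\beta+\{0,\ldots,m-1\}^n$. The cubes inside $\{0,\ldots,R-1\}^n$ contribute at most $R^n$. For each other cube choose $i$ with $m\beta_i\geqslant R$, and cut the cube into segments of $m$ points parallel to the $i$-th axis. A segment contained in $\Sigma$ contributes $0$.

A segment that meets $\Sigma$ but is not contained in it has a point $\alpha\in\Sigma$ with $\alpha+e_i\notin\Sigma$ and $\alpha_i\geqslant R$. For fixed $i$, these points are the tops of disjoint columns of $\Sigma$, each with more than $R$ points. So there are at most $n|\Sigma|/R$ such segments, and each contributes at most $m$.
\end{proof}

\subsection{Finite length and the inequality}
Put $a=\sum|a_g|$ and choose a positive multiple $R$ of $m$ with $R\geqslant 2anm$. For a finite dimensional cyclic module $N$, Lemmas \ref{Lem:elliptic} and \ref{Lem:staircase} give
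$$\dim N=\sum_g a_g\tr_N g\leqslant amR^n+\tfrac12\dim N.$$
So $\dim N\leqslant 2amR^n$. In particular, the finite codimensions of ideals of $H$ are bounded, and $H$ has a smallest ideal of finite codimension.

This holds for all $V,\Gamma,c$, and therefore for the slice algebras of Section \ref{SS_SRA}. By Proposition \ref{Prop:FL}, $H$ satisfies (FL). Theorem \ref{Thm:ineq} gives the other assertions for $H$.

It remains to treat $eHe$. The map $\I\mapsto H\I H$ embeds the ordered set of ideals of $eHe$ into that of $H$, because $e(H\I H)e=\I$. So $eHe$ satisfies (FL), and its holonomic modules have finite length by Theorem \ref{Thm:ineq}(3).

Let $M$ be an $eHe$-module and put $\tilde{M}=He\otimes_{eHe}M$. For the tensor product filtration, $\gr\tilde{M}$ is a quotient of $S(V)\otimes_{S(V)^\Gamma}\gr M$. So $\VA(\tilde{M})\subset\VA(M)$. Also $e(\Ann\tilde{M})e\subset\Ann M$, since $e\tilde{M}=M$. Therefore
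$$2\dim\VA(M)\geqslant\dim\VA(H/\Ann\tilde{M})\geqslant\dim\VA(eHe/\Ann M).$$
This completes the proof. \qed

\end{document}
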